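\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\Ao}{A^\circ}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Large stable CMC surfaces in asymptotically hyperbolic manifolds]{Global uniqueness of large stable CMC surfaces in asymptotically hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The end of an asymptotically hyperbolic $3$-manifold with positive mass aspect is foliated by stable constant mean curvature spheres. A.~Neves and G.~Tian have shown that this foliation is unique among spheres that lie far out, surround the center, and satisfy a pinching condition on their radii. In this paper, we remove all three restrictions, as well as the restriction on the genus. If the scalar curvature is at least $-6$, with equality outside of a compact set, then every closed embedded stable constant mean curvature surface that encloses a large volume is a leaf of the foliation. The pinching condition is removed without any hypothesis on the scalar curvature.
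\end{abstract}

\maketitle

\section{Introduction}

Large stable constant mean curvature (CMC) surfaces detect the mass and the center of mass of an isolated gravitational system. For asymptotically flat $3$-manifolds, they are well understood through the work of G.~Huisken and S.-T.~Yau \cite{HY}, J.~Qing and G.~Tian \cite{QT}, A.~Carlotto, O.~Chodosh, and M.~Eichmair \cite{CCE}, and O.~Chodosh and M.~Eichmair \cite{CE}. Here we establish the corresponding global uniqueness results when the cosmological constant is negative.

Our terminology is collected in Appendix \ref{sec:def}. In particular, a \emph{stable CMC surface} is connected, closed, and embedded, it encloses a compact region $\Omega$, and it is stable with respect to variations that preserve the volume. The mass aspect of an asymptotically hyperbolic $3$-manifold $(M,g)$ is a function $\mu$ on $\Sp$, and $(p_0,p) \in \R \times \R^3$ is its energy-momentum. When $(M,g)$ is asymptotic to Schwarzschild-anti-de Sitter with mass $m$, then $\mu = 4m$.

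The following existence result is due to R.~Rigger \cite{Rigger} and A.~Neves and G.~Tian \cite{NT1} for Schwarzschild-anti-de Sitter asymptotics, and to A.~Neves and G.~Tian \cite{NT2} in general.

\begin{theorem}[\cite{Rigger,NT1,NT2}] \label{thm:NT}
Let $(M,g)$ be asymptotically hyperbolic with $\mu > 0$. The complement of a compact subset of $M$ is smoothly foliated by stable CMC spheres.
\end{theorem}

We refer to this as the \emph{canonical foliation}. The uniqueness results in \cite{NT1,NT2} concern spheres that enclose a large ball and whose outer radius $\overline r$ is controlled by their inner radius $\underline r$. In \cite{NT1}, for example, $\overline r - \frac65 \underline r$ has to be very negative. R.~Mazzeo and F.~Pacard \cite{MP} and C.~Nerz \cite{Nerz} have studied other classes of asymptotics, also with a priori restrictions on the competing surfaces.

Two kinds of global results are known. S.~Brendle \cite{Brendle} has classified the closed embedded CMC surfaces of exact Schwarzschild-anti-de Sitter. O.~Chodosh, M.~Eichmair, Y.~Shi, and J.~Zhu \cite{CESZ}, extending \cite{Chodosh}, have shown that large \emph{isoperimetric} surfaces are leaves if $R \geq -6$ and $(M,g)$ is asymptotic to Schwarzschild-anti-de Sitter with positive mass. To the best of our knowledge, it has remained open whether the pinching condition can be dropped, and whether stability alone characterizes the leaves. We answer both questions.

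Our starting point is the mechanism behind the effective positive mass theorem of \cite{CCE}. Suppose that larger and larger stable CMC surfaces in an asymptotically flat manifold with $R \geq 0$ all meet a fixed compact set. In the limit, the volume constraint disappears and a complete stable minimal surface remains. Its behavior at infinity forces its total curvature to vanish. The stability inequality then shows that it is flat and totally geodesic, which is incompatible with the mass term in the Ricci tensor of Schwarzschild.

In the hyperbolic setting, the limit has mean curvature $2$. One step of this argument fails: the behavior at infinity no longer determines the total curvature. Indeed, the catenoid cousins of R.~Bryant \cite{Bryant} have embedded ends with cone angle less than $2\pi$. We recover the total curvature from the part of the closed surfaces that is \emph{lost} in the limit. We show that this part is a convex disk, and we apply the isoperimetric inequality of A.~D.~Alexandrov and G.~Bol to it.

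By a \emph{horosphere} in $(M,g)$ we mean a properly immersed, totally umbilic, flat plane of mean curvature $2$ along which $R=-6$.

\begin{theorem} \label{thm:effective}
Let $(M,g)$ be asymptotically hyperbolic with $R \geq -6$. Assume that $\mu$ has no zeros, or that $(M,g)$ contains no horosphere. Let $Z \subset M$ be compact. Every stable CMC surface that encloses a sufficiently large volume is disjoint from $Z$.
\end{theorem}

The conclusion fails in hyperbolic space. Our second result is the counterpart of the theorem of J.~Qing and G.~Tian. It makes no assumption on the scalar curvature or on the sign of the mass aspect.

\begin{theorem} \label{thm:pinching}
Let $(M,g)$ be asymptotically hyperbolic with $p_0 > |p|$. There is $r_*$ such that any two stable CMC surfaces that enclose $B_{r_*}$ and have the same mean curvature coincide.
\end{theorem}

Note that $p_0>|p|$ when $\mu>0$. The two theorems combine to give the following.

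\begin{corollary} \label{cor:point}
Let $(M,g)$ be asymptotically hyperbolic with $\mu>0$ and $R \geq -6$. Let $q \in M$. Every stable CMC surface that encloses $q$ and a sufficiently large volume is a leaf of the canonical foliation.
\end{corollary}

It remains to consider \emph{outlying} surfaces, which diverge along with the regions they enclose. In the asymptotically flat setting, their existence depends delicately on the scalar curvature; see \cite{BE,CEfar}. We rule them out when the end is vacuum and arrive at our main result.

\begin{theorem} \label{thm:main}
Let $(M,g)$ be asymptotically hyperbolic with $\mu>0$. Assume that $R \geq -6$, with equality outside of a compact set. Every stable CMC surface that encloses a sufficiently large volume is a leaf of the canonical foliation.
\end{theorem}

Several further ideas are taken from earlier work. The integral estimate in Lemma \ref{lem:basic} and the use of the Liouville equation and of the Kazdan-Warner identity in this context are due to A.~Neves and G.~Tian \cite{NT1}. Centering by a flux integral goes back to \cite{HY,QT}. The inequality of D.~Christodoulou and S.-T.~Yau is combined with estimates for nearly umbilic surfaces in \cite{CE}. Limits of isoperimetric surfaces in asymptotically hyperbolic manifolds are analyzed in \cite{JSZ,CESZ} by means of an upper bound for the Hawking mass, which is not available here. The new ingredients are the convex caps of Section \ref{sec:caps}, the analysis of concentration in Section \ref{sec:center} that replaces pinching, and the second order cancellation in Section \ref{sec:outlying} and Appendix \ref{sec:Liouville}.

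\section{Limits of large stable CMC surfaces} \label{sec:limits}

Let $(M,g)$ be asymptotically hyperbolic. We call a sequence of stable CMC surfaces $\Sigma_k$ \emph{large} if $\vol(\Omega_k) \to \infty$ and if either $R \geq -6$ on $M$ or $\min_{\Sigma_k} r \to \infty$. We often omit the index $k$, and we assume that it is sufficiently large. Constants $C$ do not depend on $k$. We write $|\Sigma|$ for the area of $\Sigma$ and let
\[
K_0 = (H^2-4)/4.
\]

\begin{lemma} \label{lem:basic}
Along a large sequence, $|\Sigma| \to \infty$, $H>2$, and $H \to 2$. There is $r_1$ such that
\begin{equation} \label{eq:basic}
K_0 |\Sigma| + \int_{\Sigma \setminus B_{r_1}} (1 - \nu(r))^2 + e^{-2r} \leq C.
\end{equation}
\end{lemma}

\begin{proof}
Fix $r_1$ large. Let $\chi$ be a smooth non-decreasing function of $r$ that vanishes for $r \leq r_1-1$ and equals $1$ for $r \geq r_1$. Integrating $\dv(\chi \nabla r) \geq \chi$ over $\Omega$, we see that $|\Sigma| \to \infty$. Comparison with a coordinate sphere at a maximum of $r$ on $\Omega$ gives $H>2$; see \eqref{eq:Hsphere}.

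Since $\nabla^2 r = \coth r \, (g - dr^2) + O(e^{-3r})$, we have that
\[
\Delta_\Sigma r = \coth r \, (1+\nu(r)^2) - H \nu(r) + O(e^{-3r}) \geq (1-\nu(r))^2 + e^{-2r} - 2K_0
\]
on the support of $\chi$. Here we have used that $\coth r \geq 1 + 2e^{-2r}$ and that $0 < H-2 \leq K_0$. Now $\int_\Sigma \chi \Delta_\Sigma r \leq 0$, so that
\[
\int_\Sigma \chi \left( (1-\nu(r))^2 + e^{-2r} \right) \leq 2K_0|\Sigma|.
\]
Thus $\int_\Sigma (R+6)$ is either non-negative or, by \eqref{eq:E}, of size $o(1) K_0|\Sigma|$. In both cases, Lemma \ref{lem:CY} bounds $K_0|\Sigma|$.
\end{proof}

By Lemma \ref{lem:curvature} and elliptic regularity, $|A|$ and $|\nabla A|$ are bounded along a large sequence.

\begin{lemma} \label{lem:limit}
Let $\{\Sigma_k\}$ be a large sequence with base points $q_k \in \Sigma_k$. A subsequence converges as pointed immersions to a complete non-compact immersed surface $\Sigma_\infty$ of mean curvature $2$ in $(M,g)$ or in $\Hy$. This surface is conformal to the plane or the cylinder, and
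\begin{equation} \label{eq:strong}
\frac12 \int_{\Sigma_\infty} (R+6+|\Ao|^2) \, \phi^2 \leq \int_{\Sigma_\infty} |\nabla \phi|^2 + K \phi^2 \quad \text{ for all } \phi \in C_c^\infty(\Sigma_\infty).
\end{equation}
If $r(q_k) \to \infty$, then the principal curvatures of $\Sigma_k$ at $q_k$ tend to $1$.
\end{lemma}

\begin{proof}
The limit exists by the curvature bounds; cf.~\cite[Appendix B]{CCE}. It is non-compact because $\Sigma_k$ is connected and $|\Sigma_k| \to \infty$. We transplant $\phi$ to $\Sigma_k$ and subtract its mean, which is $O(|\Sigma_k|^{-1})$. This changes the two sides of \eqref{eq:stable} by $O(|\Sigma_k|^{-1})$. Thus \eqref{eq:stable} holds on $\Sigma_\infty$ without the constraint, and \eqref{eq:strong} follows from \eqref{eq:potential}. Lemma \ref{lem:FCS} determines the conformal type.

If $r(q_k) \to \infty$, then $\Sigma_\infty$ lies in $\Hy$ and the stability inequality reads $\int |\Ao|^2 \phi^2 \leq \int |\nabla \phi|^2$. Logarithmic cut-off functions show that $\Ao = 0$; cf.~\cite{daSilveira}.
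\end{proof}

\begin{corollary} \label{cor:far}
Consider a large sequence with $\min_\Sigma r \to \infty$. Then $\Sigma$, viewed in the chart at infinity, is a convex sphere in $\Hy$ whose principal curvatures tend to $1$ uniformly. Moreover,
\[
K_0|\Sigma| \to 4\pi \qquad \text{ and } \qquad \int_\Sigma |\Ao|^2 + |K-K_0| \to 0.
\]
\end{corollary}

\begin{proof}
The first assertion follows from Lemma \ref{lem:limit} and Hadamard's theorem, applied in the Klein model. By \eqref{eq:basic}, $\int_\Sigma e^{-3r} \to 0$. The Gauss-Bonnet formula with \eqref{eq:Gauss}, and Lemma \ref{lem:CY}, give respectively
\[
K_0|\Sigma| = 4\pi + \frac12 \int_\Sigma |\Ao|^2 + o(1) \qquad \text{ and } \qquad 3K_0|\Sigma| + \frac12 \int_\Sigma |\Ao|^2 \leq 12\pi + o(1).
\]
The remaining assertions follow from this and \eqref{eq:Gauss}.
\end{proof}

\section{Convex caps} \label{sec:caps}

\begin{lemma} \label{lem:area}
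Along a large sequence, $|\Sigma \cap Z|$ is bounded for every compact $Z \subset M$.
\end{lemma}

\begin{proof}
If not, then by embeddedness and the curvature bounds, an unbounded number of nearly parallel sheets of $\Sigma_k$ accumulate at some point. Choose three consecutive ones. Their normals alternate because $\Sigma_k$ bounds. The limits of the first and third sheets coincide by the maximum principle. The limit of the second sheet is then the same surface with the opposite normal. They cannot both have mean curvature $2$.
\end{proof}

\begin{prop} \label{prop:horosphere}
Assume that $R \geq -6$ and that the base points in Lemma \ref{lem:limit} are bounded. Then $\Sigma_\infty$ is a horosphere. There is a divergent sequence of points of $\Sigma_\infty$ along which $\nu(r) \to 1$.
\end{prop}

\begin{proof}
Intrinsic unit balls of $\Sigma_\infty$ have area bounded below. Thus each end of $\Sigma_\infty$ has infinite area and, by Lemma \ref{lem:area}, $\Sigma_\infty$ is proper. The integral estimate in \eqref{eq:basic} passes to $\Sigma_\infty$. This proves the last assertion.

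Fix $t > r_1$ so large that the base points lie in $B_t$ and that, for large $k$, $\Sigma_k \setminus B_t$ has positive principal curvatures with respect to $\bar g$. This is possible by Lemma \ref{lem:limit}.

Each of the $N \in \{1,2\}$ ends of $\Sigma_\infty$ is conformal to a punctured disk. The differential of the radial projection to $\Sp$ is $O(e^{-r})$, so this projection has finite Dirichlet energy on the end. By the Courant-Lebesgue lemma, there are circles shrinking to the puncture whose projections have length tending to zero. A subsequence of these circles converges to a point of the ideal boundary of $\Hy$. Hence there is a closed half-space $P \subset \{r>t\}$ of $\Hy$ whose interior contains such circles arbitrarily far out in the end.

Choose one such circle in each end. Let $V \subset \Sigma_\infty$ be the compact disk or annulus they bound. We may arrange that the interior of $V$ contains the base point and any given compact set. Let $V_k \subset \Sigma_k$ be corresponding domains that converge to $V$.

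We claim that each component $\Gamma$ of $\partial V_k$ bounds a disk $D \subset \Sigma_k \cap P$, where $P$ is the half-space chosen for that end. Write $P = \{\tau \geq 0\}$ where $\tau$ is affine in the Klein model. Let $\tau_0 \in (0, \min_\Gamma \tau)$ be a regular value of $\tau$ on $\Sigma_k \cap P$. The component of $\Sigma_k \cap \{\tau \geq \tau_0\}$ that contains $\Gamma$ is compact. It has non-empty boundary because $q_k \notin P$. By convexity, all critical points of $\tau$ on it are non-degenerate extrema, and there is at least one. Its Euler characteristic is therefore positive, so it is a disk. This proves the claim.

The interior of $V_k$ is connected, disjoint from $\Gamma$, and not contained in $P$. It is thus disjoint from $D$. It follows that $\Sigma_k$ is the union of $V_k$ and $N$ disjoint disks. In particular, $\Sigma_k$ is a sphere.

The boundary of each disk $D$ has bounded length as $k \to \infty$. On the other hand, $|D| \to \infty$ because the ends of $\Sigma_\infty$ have infinite area. By \eqref{eq:Gauss}, \eqref{eq:E}, and \eqref{eq:basic},
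\[
\int_D (K-K_0)^+ \leq C \int_D e^{-3r} \leq Ce^{-t}
\]
where $C$ does not depend on $t$. Lemma \ref{lem:Bol} now gives
\[
\liminf_{k \to \infty} K_0 |\Sigma_k| \geq N(4\pi - Ce^{-t}).
\]
We let $t \to \infty$ and compare with Lemma \ref{lem:CY} for spheres. It follows that $N=1$ and that
\[
K_0|\Sigma_k| \to 4\pi \qquad \text{ and } \qquad \int_{\Sigma_k} R+6+|\Ao|^2 \to 0.
\]
Thus $\Sigma_\infty$ is a totally umbilic plane along which $R=-6$. Its Gauss curvature is $O(e^{-3r})$ and hence integrable. By the Gauss-Bonnet formula, $\int_{\Sigma_k} (K-K_0) \to 0$. The contribution of $D$ to this integral is at most $Ce^{-t}+o(1)$ in absolute value. Thus $|\int_V K| \leq Ce^{-t}$, and so
\[
\int_{\Sigma_\infty} K = 0.
\]

We finish as in \cite{FCS,CCE}. Using logarithmic cut-off functions, we may insert $1+s\phi$ in \eqref{eq:strong}, where $\phi \in C_c^\infty(\Sigma_\infty)$ and $s \in \R$. This gives $0 \leq 2s \int K\phi + O(s^2)$, so that $K=0$.
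\end{proof}

\section{Surfaces that enclose the center} \label{sec:center}

In this section, we consider stable CMC surfaces $\Sigma_k$ that enclose $B_{r_k}$ where $r_k \to \infty$. Corollary \ref{cor:far} applies to them. We define $\varepsilon>0$ by $H = 2+4\varepsilon^2$.

The function $c = \bar g(\partial_r, \bar\nu)$ is positive because $\Sigma$ is convex and surrounds the origin. Its gradient is $(\bar A - c \coth r) \nabla^\Sigma r$. At a minimum of $c$, either $c=1$ or $c \coth r$ is a principal curvature. It follows that $c \to 1$ uniformly.

In particular, $\Sigma$ is a graph $\{r = u(x)\}$ over $\Sp$. From now on, derivatives and integrals of functions on $\Sp$ are taken with respect to $g_0$. We have that $c^{-2} = 1 + |\nabla u|^2/\sinh^2 u$. The first variation of the area $\int c^{-1} \sinh^2 u$ gives
\begin{equation} \label{eq:graph}
(\bar H - 2) \sinh^2 u = -\dv(c\nabla u) + 1 + G - e^{-2u} \quad \text{ where } \quad G = \frac{(1-c)^2}{c} \sinh u \cosh u.
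\end{equation}
By \eqref{eq:Hsphere} and \eqref{eq:compare},
\begin{equation} \label{eq:diff}
(\bar H - H) \sinh^2 u = e^{-u}(\mu + o(1))
\end{equation}
uniformly. The fields $X_i = x_i \partial_r + \coth r \, \nabla x_i$ are Killing fields of $\Hy$. Thus both $\bar g(X_i,\bar\nu)$ and $\bar H \bar g(X_i,\bar\nu)$ integrate to zero over $\Sigma$ with respect to $\bar g$. Since $H$ is constant, we obtain the flux formula
\begin{equation} \label{eq:flux}
\int_{\Sp} (\bar H - H) \sinh^2 u \, \left( x_i - \coth u \, \nabla x_i \cdot \nabla u \right) = 0.
\end{equation}
We also note that
\begin{equation} \label{eq:linear}
\int_{\Sp} \mu \, (x_i \varphi + \nabla x_i \cdot \nabla \varphi) = a_0 p_i + a_i p_0 \qquad \text{ when } \varphi = a_0 + a \cdot x.
\end{equation}

\begin{prop} \label{prop:center}
Assume that $p_0>|p|$. The functions $w = u + \log \varepsilon$ are bounded in $W^{2,4}(\Sp)$. They converge in $C^1(\Sp)$ to $-\log \varphi_0$ where
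\[
\varphi_0 = \frac{p_0 - p \cdot x}{\sqrt{p_0^2 - |p|^2}}.
\]
\end{prop}

\begin{proof}
It suffices to prove this for a subsequence. By \eqref{eq:graph} and \eqref{eq:diff},
\begin{equation} \label{eq:PDE}
-\dv(c \nabla u) + 1 = \varepsilon^2 e^{2u} - G + o(1)
\end{equation}
uniformly. Corollary \ref{cor:far} gives $\int \varepsilon^2 e^{2u} = (1+o(1)) K_0|\Sigma| \to 4\pi$. Integrating \eqref{eq:PDE}, we see that $\int G \to 0$. Moreover, since $c \to 1$,
\begin{equation} \label{eq:G}
G = o(1) |\nabla u|^2 \qquad \text{ and } \qquad (1-c)^2|\nabla u|^2 = o(1) \, G.
\end{equation}
Let $v$ be the difference of $u$ and its mean, and write $\varepsilon^2 e^{2u} = \lambda e^{2v}$. The constants $\lambda$ are bounded by Jensen's inequality. We have shown that
\[
-\Delta v + 1 = \lambda e^{2v} + F + \dv Y \quad \text{ where } \quad \|F\|_{L^1} + \|Y\|_{L^2} \to 0.
\]
Passing to a subsequence, we may assume that $\lambda \to \lambda_\infty$, that $\lambda e^{2v}$ converges to a measure $\omega$ of mass $4\pi$, and that $v \to v_\infty$ almost everywhere and weakly in $W^{1,3/2}$. Here, $-\Delta v_\infty + 1 = \omega$.

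We split $v$ into the Green potentials of the three terms on the right. The first is bounded below. Lemma \ref{lem:BM} shows that the exponentials of the absolute values of the other two are bounded in every $L^s$ with $s<\infty$. Thus $e^{-v}$ is bounded in every such $L^s$. The same lemma shows that
\begin{equation} \label{eq:BM}
e^{v} \text{ is bounded in } L^s \text{ near } y \in \Sp \quad \text{ whenever } \quad s \, \omega(\{y\}) < 4\pi.
\end{equation}

Suppose that $\lambda_\infty>0$. Then $e^{2v_\infty}$ is integrable by Fatou's lemma, so all atoms of $\omega$ have mass less than $2\pi$. By \eqref{eq:BM}, $\omega = \lambda_\infty e^{2v_\infty}$. In particular, there are no atoms, and $e^v$ is bounded in every $L^s$. It follows that $\lambda_\infty e^{2v_\infty} g_0$ is a smooth metric of curvature one. Hence $e^{-v_\infty} = a_0 + a \cdot x$ with $a_0^2 - |a|^2 = \lambda_\infty$.

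Suppose that $\lambda_\infty = 0$. By \eqref{eq:BM}, $\omega$ is supported on its atoms of mass at least $2\pi$. Assume that there are two of them. Each then has mass $2\pi$. On a fixed closed round annulus that separates them, $\int e^{2u} = o(\varepsilon^{-2}) = o(|\Sigma|)$. By the Cauchy-Schwarz inequality, the curve in $\Sigma$ above one of the circles of this annulus has length $o(|\Sigma|^{1/2})$. It bounds a disk $D$ with $|D| = (1/2+o(1))|\Sigma|$ and $K_0|D| \to 2\pi$. This contradicts Lemma \ref{lem:Bol}. Thus $\omega = 4\pi \delta_y$ for some $y$, and $e^{-v_\infty}$ is a positive multiple of $1 - y \cdot x$.

In either case, $e^{-v_\infty} = a_0 + a \cdot x$ with $a_0>0$ and $a_0^2-|a|^2 = \lambda_\infty$. By \eqref{eq:diff} and \eqref{eq:flux},
\[
\int_{\Sp} (\mu+o(1)) \, e^{-v} \left( x_i - (1+o(1)) \nabla x_i \cdot \nabla v \right) = 0.
\]
Since $e^{-v}$ converges in $L^3$, we may pass to the limit. Using \eqref{eq:linear}, we find that $a = -a_0 \, p/p_0$. Thus $\lambda_\infty>0$. It follows that $e^{\pm w}$ is bounded in every $L^s$ and that $w = v + \frac12 \log \lambda$ converges to $-\log \varphi_0$ almost everywhere.

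By \eqref{eq:PDE} and \eqref{eq:G},
\[
-\dv(c\nabla w) \leq e^{2w} \qquad \text{ and } \qquad -\dv(c \nabla e^{-w}) \leq 2e^{-w}.
\]
The local maximum principle \cite[Theorem 8.17]{GT} shows that $|w| \leq C$. We expand the divergence in \eqref{eq:PDE} and use that $|\nabla u|/\sinh u \to 0$ to obtain
\[
|\Delta w| \leq C + o(1) \left( |\nabla^2 w| + |\nabla w|^2 \right).
\]
The Calder\'on-Zygmund estimate and the inequality $\|\nabla w\|_{L^8}^2 \leq C \|w\|_{L^\infty} \|w\|_{W^{2,4}}$ now bound $w$ in $W^{2,4}$, which embeds compactly in $C^1$.
\end{proof}

\section{Outlying surfaces} \label{sec:outlying}

In Section \ref{sec:caps}, we showed that the inequality of Lemma \ref{lem:CY} becomes an equality in the limit. For outlying surfaces, we show that this is true to second order in the deviation of $g$ from $\bar g$.

\begin{prop} \label{prop:outlying}
Assume that $\mu$ has no zeros and that $R=-6$ outside of a compact set. There is no large sequence with $\min_{\Omega_k} r \to \infty$.
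\end{prop}

\begin{proof}
Suppose that there is such a sequence. By Corollary \ref{cor:far}, $\Omega$ is a convex body in $\Hy$. Let $q \in \Sigma$ be its point closest to the origin and let $\delta = e^{-3r(q)}$. We use the ball model centered at $q$, so that
\[
\bar g = \varrho^{-2} g_e \quad \text{ where } \quad \varrho = \frac{1-|\xi|^2}{2} = \frac{1}{1+\cosh d}.
\]
Here, $g_e$ is the Euclidean metric, $\xi$ is the position vector, and $d$ is the hyperbolic distance from $q$. By convexity and the law of cosines, $\cosh r \geq \cosh r(q) \cosh d$ on $\Omega$. Thus
\begin{equation} \label{eq:decay}
e^{-3r} \leq C \delta \varrho^3 \quad \text{ on } \Omega.
\end{equation}
In particular, $\tilde g = \varrho^2 g$ satisfies $\tilde g = g_e + O(\delta)$ in the Euclidean $C^2$-norm on $\Omega$.

We first show that $\Sigma$ is within $O(\delta)$ of a Euclidean sphere. By Corollary \ref{cor:far} and conformal invariance, the Euclidean trace-free second fundamental form $\Ao_e$ tends to zero in $L^2$. The Euclidean diameter of $\Sigma$ lies between $1/2$ and $2$. By Lemma \ref{lem:round} (i), we may identify $\Sigma$ with $\Sp$ so that $\bar g$ induces the metric $\bar z^{-2} g_0$ where $C^{-1} \varrho \leq \bar z \leq C\varrho$.

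Since $H$ is constant, \eqref{eq:compare} and \eqref{eq:decay} give $|d\bar H|_{\bar g} \leq C\delta\varrho^3$. The Codazzi equation in $\Hy$ reads
\[
\dv_{g_0} \bar A^\circ = \tfrac12 \bar z^{-2} d\bar H.
\]
The right hand side is $O(\delta)$ with respect to $g_0$. The divergence is elliptic on trace-free symmetric tensors, and it is injective because $\Sp$ has no non-zero holomorphic quadratic differentials. Thus $\|\bar A^\circ\|_{W^{1,4}(g_0)} \leq C\delta$. In particular,
\begin{equation} \label{eq:Ao}
|\Ao|_g \leq C\delta\varrho^2.
\end{equation}
The same $W^{1,4}$-bound holds for $\Ao_e = \varrho \bar A^\circ$. By the Euclidean Codazzi equation, the oscillation of the Euclidean mean curvature is $O(\delta)$. Hence the Euclidean principal curvatures are $\lambda + O(\delta)$ for a constant $\lambda \in [C^{-1},C]$. It follows that there is $\xi_0 \in \R^3$ such that the field $X = \xi - \xi_0$ satisfies
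\[
|X - \lambda^{-1}\nu_e|_{g_e} \leq C\delta \quad \text{ on } \Sigma.
\]
Moreover, the Gauss curvature of $\Sigma$ with respect to $\tilde g$ is $\lambda^2 + O(\delta)$. By Lemma \ref{lem:round} (ii), there is a new identification of $\Sigma$ with $\Sp$ for which $g$ induces the metric
\[
z^{-2} g_0 \quad \text{ where } \quad z = (1+O(\delta)) \lambda \varrho.
\]

Let $F = z^{-3}(K-K_0)$. By \eqref{eq:Gauss}, we have $K - K_0 = -E(\nu,\nu) - |\Ao|^2/2$ where $E = \Ric + 2g$. Using \eqref{eq:E}, \eqref{eq:decay}, and \eqref{eq:Ao}, we see that $|F| \leq C\delta$. Using also that $|X - z^{-1}\nu|_g \leq C\delta/\varrho$, we find
\[
\int_{\Sp} F = \int_\Sigma z^{-1}(K-K_0) = -\int_\Sigma E(X,\nu) + O(\delta^2).
\]
Since $R=-6$ on $\Omega$, the tensor $E$ is trace-free and divergence-free there. As in the Pohozaev identity of R.~Schoen \cite{Schoen},
\[
\int_\Sigma E(X,\nu) = \frac12 \int_\Omega \langle E, \mathcal{L}_X g \rangle = \frac12 \int_\Omega \left\langle E, \varrho^{-2}(\mathcal{L}_X \tilde g - 2\tilde g) \right\rangle = O(\delta^2).
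\]
Indeed, the two factors in the last integrand have norms $O(\delta\varrho^3)$ and $O(\delta)$, while the volume element is comparable to $\varrho^{-3} d\xi$. Thus $\int_{\Sp} F = O(\delta^2)$, and Lemma \ref{lem:Liouville} applies with $\kappa = K_0$. Together with Lemma \ref{lem:CY} and the Gauss-Bonnet formula, it gives
\[
\frac16 \int_\Sigma |\Ao|^2 \leq 4\pi - K_0|\Sigma| = \int_{\Sp} Fz = o(\delta^2).
\]
In view of the Codazzi equation $\dv_\Sigma \Ao = E(\nu, \cdot)$, the tangential part of $\delta^{-1}E(\nu,\cdot)$ tends to zero in the sense of distributions.

To conclude, we use the upper half-space model with height function $y$, placing $q$ at $(0,0,1)$ and the origin of the chart vertically above $q$. By Lemma \ref{lem:limit}, the surfaces with base points $q$ converge to the Euclidean sphere with north pole $(0,0,1)$ and south pole $(0,0,0)$, with the south pole removed. We may assume that the radial projections of $q$ converge to some $x \in \Sp$. By \eqref{eq:E}, the components of $\delta^{-1}E$ in the frame $y\partial_y, y\partial_1, y\partial_2$ subconverge to $4y^3 \mathcal{M}$, where $\mathcal M$ is a constant trace-free symmetric matrix with $-\mu(x)$ as an eigenvalue. We have shown that every normal vector of the limit is an eigenvector of $\mathcal M$. Thus $\mathcal M=0$, contrary to $\mu(x) \neq 0$.
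\end{proof}

\section{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{thm:effective}]
Otherwise, there is a large sequence whose members all meet $Z$. Proposition \ref{prop:horosphere} provides a horosphere. By \eqref{eq:Gauss}, $E(\nu,\nu)=0$ along it. On the other hand, along a divergent sequence of points where $\nu(r) \to 1$, we have $e^{3r}E(\nu,\nu) = -4\mu + o(1)$ by \eqref{eq:E}. Thus $\mu$ has a zero. This contradicts both alternatives of the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinching}]
Given $w \in W^{2,4}(\Sp)$ and $\varepsilon>0$ small, let $H(w)$ and $\bar H(w)$ be the mean curvatures of the graph of $u = w - \log\varepsilon$ with respect to $g$ and $\bar g$. We claim that
\begin{align}
(\bar H(w) - 2 - 4\varepsilon^2) \sinh^2 u &= -\Delta w + 1 - e^{2w} + \varepsilon^2 N_1(w), \label{eq:N1} \\
(\bar H(w) - H(w)) \sinh^2 u &= \varepsilon \mu e^{-w} + \varepsilon^2 N_2(w), \label{eq:N2}
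\end{align}
where, on bounded subsets of $W^{2,4}$ and uniformly in $\varepsilon$,
\[
\|N_i(w)\|_{L^2} \leq C \qquad \text{ and } \qquad \|N_i(w') - N_i(w)\|_{L^2} \leq C\|w'-w\|_{W^{2,2}}.
\]
Indeed, \eqref{eq:N1} follows from \eqref{eq:graph} because now $1-c = O(\varepsilon^2)$. For \eqref{eq:N2}, we use \eqref{eq:compare} to compare the graph with the coordinate sphere through the same point, for which \eqref{eq:Hsphere} holds. Their normals differ by $O(\varepsilon)$ and their second fundamental forms by $O(\varepsilon)(1+|\nabla^2 w|)$. In both cases, $N_i$ is an affine function of $\nabla^2 w$ whose coefficients are bounded and Lipschitz in $(w,\nabla w)$, uniformly in $x$ and $\varepsilon$. The estimates follow from the embeddings $W^{2,4} \subset C^1$ and $W^{2,2} \subset W^{1,4}$.

If the theorem fails, there are two sequences $\Sigma_k \neq \Sigma_k'$ as in Section \ref{sec:center} with equal mean curvatures. By Proposition \ref{prop:center}, the corresponding functions $w$ and $w'$ are bounded in $W^{2,4}$ and converge to $-\log\varphi_0$ in $C^1$. Let
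\[
\eta = (w'-w)/\|w'-w\|_{W^{2,2}}.
\]
By \eqref{eq:N1} and \eqref{eq:N2}, $\Delta \eta + 2\varphi_0^{-2}\eta \to 0$ in $L^2$. Thus $\eta$ subconverges in $W^{2,2}$ to a non-zero first eigenfunction of the round metric $\varphi_0^{-2}g_0$. Writing $\varphi_0 = a_0 + a \cdot x$, these eigenfunctions have the form $\psi/\varphi_0$ where
\[
\psi = b_0 + b \cdot x \qquad \text{ and } \qquad a_0b_0 = a \cdot b.
\]
We subtract the flux formulae \eqref{eq:flux} for the two surfaces, divide by $\varepsilon\|w'-w\|_{W^{2,2}}$, and pass to the limit using \eqref{eq:N2}. This gives
\[
\int_{\Sp} \mu \, (x_i\psi + \nabla x_i \cdot \nabla\psi) = 0.
\]
By \eqref{eq:linear}, $\psi$ is a multiple of $\varphi_0$. Since $a_0^2-|a|^2=1$ and $a_0b_0 = a \cdot b$, it follows that $\psi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:point} and Theorem \ref{thm:main}]
Suppose that there is a large sequence that contains no leaf of the canonical foliation. In the case of the corollary, we assume that $q \in \Omega_k$. By Theorem \ref{thm:effective}, $\min_{\Sigma_k} r \to \infty$. Passing to a subsequence, either $\min_{\Omega_k} r \to \infty$ or $\Sigma_k$ encloses $B_{r_k}$ where $r_k \to \infty$. The first alternative is excluded by $q \in \Omega_k$ or by Proposition \ref{prop:outlying}, respectively.

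By Lemma \ref{lem:basic}, the mean curvatures of the $\Sigma_k$ and those of the leaves tend to $2$ from above. By continuity, for large $k$ there is a leaf that encloses $B_{r_*}$ and has the same mean curvature as $\Sigma_k$. Theorem \ref{thm:pinching} shows that $\Sigma_k$ is this leaf.
\end{proof}

\appendix

\section{Notions and conventions} \label{sec:def}

We write $g_0$ for the round metric of the unit sphere $\Sp \subset \R^3$, $x = (x_1,x_2,x_3)$ for its position vector, and $\bar g = dr^2 + \sinh^2 r \, g_0$ for the metric of $\Hy$.

Let $(M,g)$ be a connected, orientable, complete Riemannian $3$-manifold with compact, possibly empty boundary. Following \cite{NT2}, we call it \emph{asymptotically hyperbolic} if the complement of a compact set is identified with $(r_0,\infty) \times \Sp$ so that
\[
g = \bar g + \frac{h}{3\sinh r} + Q \qquad \text{ where } \qquad \sum_{j=0}^3 |\bar\nabla^j Q|_{\bar g} = O(e^{-4r}).
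\]
Here, $h$ is a smooth symmetric $2$-tensor on $\Sp$. We set $r=r_0$ on the compact set and let $B_t = \{r \leq t\}$. Up to normalization, the \emph{mass aspect} and the \emph{energy-momentum} are
\[
\mu = \tr_{g_0} h, \qquad p_0 = \int_{\Sp} \mu, \qquad p = \int_{\Sp} \mu \, x.
\]

A \emph{stable CMC surface} is a connected, closed, embedded surface $\Sigma$ in the interior of $M$ that separates $M$, has constant mean curvature, and satisfies
\begin{equation} \label{eq:stable}
\int_\Sigma (|A|^2 + \Ric(\nu,\nu)) \, \phi^2 \leq \int_\Sigma |\nabla\phi|^2 \qquad \text{ whenever } \int_\Sigma \phi = 0.
\end{equation}
Separation is automatic when $M$ is diffeomorphic to $\R^3$ with finitely many balls removed. The region $\Omega$ \emph{enclosed} by $\Sigma$ is the closure of the bounded component of $M \setminus \Sigma$. The unit normal $\nu$ points out of $\Omega$. We write $A = \nabla\nu$ for the second fundamental form, $H$ for its trace, $\Ao$ for its trace-free part, and $K$ for the Gauss curvature. A bar indicates that a quantity is computed with respect to $\bar g$.

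With $E = \Ric + 2g$ and $K_0 = (H^2-4)/4$, the Gauss equation gives
\begin{align}
K &= K_0 - \tfrac12|\Ao|^2 + \tfrac12(R+6) - E(\nu,\nu), \label{eq:Gauss} \\
|A|^2 + \Ric(\nu,\nu) &= 3K_0 + \tfrac12(R+6+|\Ao|^2) - K. \label{eq:potential}
\end{align}

The coordinate spheres have shape operator $\coth r \, \mathrm{Id} - 4e^{-3r}h + O(e^{-4r})$, where an index of $h$ is raised with $g_0$. Their mean curvature is
\begin{equation} \label{eq:Hsphere}
2\coth r - 4\mu e^{-3r} + O(e^{-4r}),
\end{equation}
and the radial derivative of the error term is also $O(e^{-4r})$. Let $e_1,e_2$ be an orthonormal frame for $g_0$. The Riccati, Gauss, and Codazzi equations show that, in the frame $\partial_r, e_1/\sinh r, e_2/\sinh r$,
\begin{equation} \label{eq:E}
E = 4e^{-3r} \begin{pmatrix} -\mu & 0 \\ 0 & \mu \, \mathrm{Id} - h \end{pmatrix} + O(e^{-4r}) \qquad \text{ and } \qquad R+6 = O(e^{-4r}).
\end{equation}

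For an arbitrary surface in the end, $|A - \bar A| \leq Ce^{-3r}(1+|\bar A|)$ and
\begin{equation} \label{eq:compare}
H - \bar H = \alpha(\bar\nu) + \langle \beta(\bar\nu), \bar A \rangle.
\end{equation}
Here, $\alpha$ and $\beta$ are universal smooth expressions in $\bar\nu$, $g-\bar g$, and $\bar\nabla g$ that vanish when $g - \bar g$ and $\bar\nabla g$ do. We view them as defined on the unit tangent bundle of the end. They and their derivatives along the fibers are $O(e^{-3r})$, and this remains true after one further derivative along the base.

\section{Results from the literature} \label{sec:tools}

\begin{lemma}[{\cite{CY}; see also \cite[Appendix D]{CCE}}] \label{lem:CY}
Every stable CMC surface satisfies
\[
3K_0|\Sigma| + \frac12 \int_\Sigma R+6+|\Ao|^2 \leq 16\pi.
\]
If $\Sigma$ is a sphere, this holds with $12\pi$ in place of $16\pi$.
\end{lemma}

\begin{lemma}[{\cite[Proposition 2.2]{EM}; see also \cite[Appendix D]{CCE}}] \label{lem:curvature}
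In a homogeneously regular $3$-manifold, the second fundamental form of a stable CMC surface is bounded in terms of an upper bound for $|H|$.
\end{lemma}

To apply this result, we extend $(M,g)$ across its boundary.

\begin{lemma}[\cite{FCS}] \label{lem:FCS}
A complete, non-compact, orientable surface on which $-\Delta+K$ is non-negative is conformal to $\mathbb{C}$ or to $\mathbb{C} \setminus \{0\}$.
\end{lemma}

\begin{lemma}[{Alexandrov, Bol; see \cite[Section 2.2]{BZ}}] \label{lem:Bol}
Let $D$ be a compact Riemannian disk and let $K_0 \geq 0$ be a constant. Then
\[
\operatorname{length}(\partial D)^2 \geq \left( 4\pi - 2\int_D (K-K_0)^+ - K_0|D| \right) |D|.
\]
\end{lemma}

\begin{lemma}[\cite{BM,Moser}] \label{lem:BM}
Let $v$ be a function on $\Sp$ with mean zero and let $s>0$. If $-\Delta v$ is the difference of a function $F$ and its mean, and if $s\|F\|_{L^1} \leq \theta < 4\pi$, then $\int e^{s|v|} \leq C(\theta)$. If $\|\nabla v\|_{L^2} \leq 1$, then $\int e^{s|v|} \leq C(s)$.
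\end{lemma}

\begin{lemma} \label{lem:round}
The following hold when $\epsilon>0$ is sufficiently small.
\begin{itemize}
\item[(i)] \emph{(\cite{DM1,DM2})} A closed connected surface in $\R^3$ of area $4\pi$ with $\|\Ao\|_{L^2} \leq \epsilon$ has a conformal parametrization by $\Sp$ that is within $C\epsilon$ of a translate of the identity in $W^{2,2}$ and whose conformal factor is within $C\epsilon$ of $1$ in $L^\infty$.
\item[(ii)] \emph{(\cite{KS})} A metric on the sphere with $|K-1| \leq \epsilon$ is isometric to $e^{2v}g_0$ for a function $v$ with $|v| \leq C\epsilon$.
\end{itemize}
\end{lemma}

\section{A degenerating Liouville equation} \label{sec:Liouville}

The left hand side of \eqref{eq:z} below is the Gauss curvature of $z^{-2}g_0$.

\begin{lemma} \label{lem:Liouville}
Consider sequences of smooth functions $z>0$ and $F$ on $\Sp$, and of constants $\kappa \to 0$ and $0 < \delta \to 0$, such that
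\begin{equation} \label{eq:z}
z\Delta z - |\nabla z|^2 + z^2 = \kappa + Fz^3.
\end{equation}
Assume that $C^{-1} \leq \max z \leq C$, that $|F| \leq C\delta$, and that $|\int F| \leq C\delta^2$. Then $\int Fz = o(\delta^2)$.
\end{lemma}

\begin{proof}
Let $T = z^{-1}(\nabla^2 z)^\circ$. Differentiating \eqref{eq:z}, we obtain
\begin{equation} \label{eq:T}
\dv T = \tfrac12 z^{-2} \nabla(Fz^3) = \tfrac12 \nabla(Fz) + F\nabla z.
\end{equation}
The divergence is elliptic and injective on trace-free symmetric tensors. Thus
\[
\|T\|_{L^4} \leq C\|\dv T\|_{W^{-1,4}} \leq C\delta \, (1+\|\nabla z\|_{L^4}).
\]
Let $L = a_0 + a \cdot x$ be the $L^2$-projection of $z$ to the kernel of the trace-free Hessian. It is bounded, and $\|z-L\|_{W^{2,4}} \leq C\|T\|_{L^4}$. Absorbing, we find that $z = L + \delta\zeta$ where $\zeta$ is bounded in $W^{2,4}$. Since $z>0$ and $\max z \geq C^{-1}$, the number $a_0$ is bounded away from zero. After scaling, we may assume that $L = 1+\ell$ where $\ell = a \cdot x$.

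Now \eqref{eq:z} reads
\[
1-|a|^2 + \delta \, (L\Delta\zeta + 2\zeta - 2\nabla\ell \cdot \nabla\zeta) + O(\delta^2) = \kappa + Fz^3
\]
in $L^4$. In particular, $1-|a|^2 = \kappa + O(\delta) \to 0$.

Pairing \eqref{eq:T} with the conformal fields $\nabla x_i$ gives the identities of J.~Kazdan and F.~Warner \cite{KW},
\[
\int F \, (zx_i + \nabla x_i \cdot \nabla z) = 0.
\]
Since $Lx_i + \nabla x_i \cdot \nabla L = x_i + a_i$, they imply that $\int Fx_i = O(\delta^2)$. Multiplying them by $a_i$ and summing, we also find that
\begin{equation} \label{eq:Fz}
\int Fz = (1-|a|^2) \int F + \delta \int F \left( (1-\ell)\zeta - \nabla\ell \cdot \nabla\zeta \right).
\end{equation}
The first term on the right is $o(\delta^2)$.

To treat the second term, we pass to a subsequence along which $a$ converges, $\zeta$ converges in $C^1$ and weakly in $W^{2,4}$, and $F/\delta$ converges weakly-$*$ in $L^\infty$ to some $\hat F$. From now on, $a$, $\ell$, $L$, and $\zeta$ denote the limits. Then $|a|=1$, the function $\hat F$ is orthogonal to $1,x_1,x_2,x_3$, and
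\[
L\Delta\zeta + 2\zeta - 2\nabla\ell \cdot \nabla\zeta = \hat\kappa + L^3\hat F
\]
for a constant $\hat\kappa$. Let $y \in \R^2$ be stereographic coordinates with pole $-a$, so that $L = 2/(1+|y|^2)$ and $g_0 = L^2 dy^2$. Let $\sigma = \zeta/L$ and $f = L^3\hat F$. Then $f = O(|y|^{-6})$, and $f$ is orthogonal to $1,y_1,y_2,|y|^2$ with respect to $dy$. Using that $|\nabla\ell|^2 = L(1-\ell)$ and $\nabla\ell = -y \cdot \partial_y$, we compute
\[
\Delta_y \sigma = \hat\kappa + f \qquad \text{ and } \qquad \int_{\Sp} \hat F \left( (1-\ell)\zeta - \nabla\ell \cdot \nabla\zeta \right) = \int_{\R^2} f \, y \cdot \partial_y \sigma \, dy.
\]

Write $\sigma = \sigma_0 + \sigma_1$ where $\sigma_0$ is the Newtonian potential of $f$. Since $\zeta$ is continuous at the pole, $\sigma/|y|^2$ has a limit at infinity. By Liouville's theorem, $\sigma_1$ is a linear combination of $1,y_1,y_2,|y|^2$. It therefore does not contribute to the last integral. Finally, by symmetrization,
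\[
\int_{\R^2} f \, y \cdot \partial_y\sigma_0 \, dy = \frac{1}{2\pi} \iint f(y)f(y') \frac{y \cdot (y-y')}{|y-y'|^2} \, dy \, dy' = \frac{1}{4\pi} \left( \int_{\R^2} f \, dy \right)^2 = 0.
\]
Thus the second term in \eqref{eq:Fz} is $o(\delta^2)$ as well.
\end{proof}

\end{document}
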